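\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\X}{\mathfrak{X}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Mod}{Mod}

\title{Hitchin representations are determined by their unmarked simple lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Hitchin representation of a closed surface group of genus at least three is determined, up to homeomorphisms of the surface and duality, by the set of Hilbert lengths of its simple closed curves. No marking, multiplicities or genericity assumption are needed, and the set also determines the genus and the dimension. In particular, this applies to convex real projective surfaces. We also prove that two inequivalent Hitchin representations of such a group share only a set of simple lengths of density zero.
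\end{abstract}

\maketitle

\section{Introduction}

Ever since Kac asked whether the shape of a drum can be heard \cite{Kac}, geometric structures have been tested against the lists of numbers they produce. We do this for Hitchin representations of a closed surface group into $\mathrm{PSL}_m(\R)$, $m\geqslant3$, the higher rank relatives of hyperbolic metrics. Such a representation gives a length to every closed curve. The list of all these lengths does not determine it, since the isospectral surfaces of Vign\'eras and Sunada \cite{Vig,Sun} yield counterexamples for every $m$. On the other hand, Bridgeman, Canary and Labourie \cite{BCL} showed that the simple curves carry enough information, provided that each number stays attached to its curve.

Picture the simple curves as the keys of an instrument and their lengths as pitches. A marked rigidity theorem lets the listener watch the keyboard. We ask whether the instrument can be identified by a listener who learns only which pitches occur.

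Let $S$ be a closed orientable surface of genus $g\geqslant 2$. Let $V(S)$ be the set of isotopy classes of unoriented essential simple closed curves, which we call \emph{curves}.

\begin{Definition}
Let $\rho:\pi_1(S)\to\mathrm{PSL}_m(\R)$ be a Hitchin representation, and let $\lambda_1>\dots>\lambda_m$ be the logarithms of the moduli of the eigenvalues of $\rho(\gamma)$. The \emph{Hilbert length} of $\gamma$ is $\ell_\rho(\gamma)=\lambda_1-\lambda_m$. The \emph{simple length set} of $\rho$ is
\[
\mathcal L_\rho=\{\ell_\rho(\gamma):\gamma\in V(S)\}\subset\R .
\]
\end{Definition}

This set is unchanged if $\rho$ is composed with a homeomorphism, or replaced by its dual $\rho^*=(\rho^{-1})^{T}$. Our first main result says that there is no other ambiguity.

\begin{Theorem}\label{main1}
Let $\rho:\pi_1(S)\to\mathrm{PSL}_m(\R)$ and $\rho':\pi_1(S')\to\mathrm{PSL}_{m'}(\R)$ be Hitchin representations, where $S$ has genus at least $3$. If $\mathcal L_\rho=\mathcal L_{\rho'}$, then $m=m'$, and there is a homeomorphism $f:S\to S'$ such that $\rho'\circ f_*$ is conjugate in $\mathrm{PGL}_m(\R)$ to $\rho$ or to $\rho^*$.
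\end{Theorem}

For $m=3$, Hitchin representations are the holonomies of convex real projective structures \cite{CG}, and $\ell_\rho$ is length in the Hilbert metric, up to normalization. Hence:

\begin{Corollary}
Two closed orientable convex real projective surfaces of genus at least $3$ with the same set of lengths of simple closed geodesics are projectively equivalent or dual.
\end{Corollary}

Much less than the whole set is needed. The number of curves of length at most $L$ has order $L^{6g-6}$, which suggests the following terminology.

\begin{Definition}
A subset of $V(S)$ has \emph{density zero} if it contains $o(L^{6g-6})$ curves of length at most $L$. This does not depend on the hyperbolic or Hilbert length used.
\end{Definition}

Our second main result accounts for almost all coincidences between simple lengths.

\begin{Theorem}\label{main2}
Let $g\geqslant2$, let $\rho,\rho'$ be Hitchin representations of $\pi_1(S)$, of any dimensions, and put
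\[
\mathcal G=\{f\in\Mod^\pm(S):\ell_{\rho'}(f\gamma)=\ell_\rho(\gamma)\text{ for all }\gamma\in V(S)\}.
\]
The curves $\gamma$ for which some curve $\delta\notin\mathcal G\gamma$ satisfies $\ell_{\rho'}(\delta)=\ell_\rho(\gamma)$ form a set of density zero.
\end{Theorem}

\begin{Corollary}\label{cor2}
Let $g\geqslant3$, and let $\rho,\rho'$ be Hitchin representations of $\pi_1(S)$. Either the conclusion of Theorem~\ref{main1} holds, or $\{\gamma\in V(S):\ell_\rho(\gamma)\in\mathcal L_{\rho'}\}$ has density zero.
\end{Corollary}

Our starting point is the mechanism of Tan and Yang \cite{TY}. Under repeated Dehn twists a length function becomes asymptotically linear, and they use this to recover lengths from much coarser data. They also use limits of twists to detect disjointness, and so reach the rigidity of the curve complex.

To recover a lost marking we need linearity on families of curves much larger than a twist orbit. We therefore cut lamination space into polynomially many cones, on each of which length is linear up to an exponentially small error. This forces most coincidences of lengths to come from finitely many linear maps. These maps preserve disjointness on suitable finite sets of curves, and so are locally multiples of mapping classes. Two further steps use the algebraic nature of Hitchin representations. A \L ojasiewicz inequality spreads an equality of lengths from a set of positive measure to all curves. Then a vector-valued form of the twist asymptotics separates $\lambda_1$ from $\lambda_m$.

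\subsection*{Some remarks on history.}
McShane and Parlier \cite{MP} used Dehn twists to study coincidences of simple lengths on hyperbolic surfaces. Baik, Choi and Kim \cite{BCK} proved that the unmarked simple length spectrum determines a generic hyperbolic surface, and Aougab, Lahn, Loving and Miller \cite{ALLM} studied the question for covers. Battista, Le Quellec and Souto \cite{BLS} obtained further generic results, including versions for quasi-Fuchsian groups.

In higher rank, \cite{BCL} proves marked simple length rigidity in genus at least $3$: for $\lambda_1$ in every dimension, and for the Hilbert length when $m=3$. Simple Hilbert lengths of Hitchin representations are also the subject of the recent preprint \cite{SH}. We do not use that preprint, and we claim no priority for the marked statement proved along the way (Proposition~\ref{marked}). Our contribution is the recovery of the marking for every Hitchin representation. In genus two we recover the marking but do not obtain the full conclusion of Theorem~\ref{main1}.

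\subsection*{Outline of the paper.}
Section~\ref{pre} introduces regular length functions and shows that Hilbert lengths are examples. Section~\ref{gen} studies coincidences between two regular length functions. The main theorems are proved in Section~\ref{app}.

\section{Preliminaries}\label{pre}

Write $\pi=\pi_1(S)$ and $d=6g-6$. We fix a hyperbolic metric on $S$, with universal cover $\HH$. The letters $C,c$ denote positive constants whose values may change.

\subsection{Regular length functions}

A geodesic current $\mu$ is a $\pi$-invariant Radon measure on the unoriented geodesics of $\HH$. For a geodesic $\gamma$, let $s_\gamma$ be $0$ on one side of $\gamma$, $1$ on the other side, and $\frac12$ on $\gamma$. Then
\[
D(v,w)=\int|s_\gamma(v)-s_\gamma(w)|\,d\mu(\gamma)
\]
is an invariant pseudometric, additive along geodesics. The intersection number $\ell=i(\mu,\cdot)$ is continuous on currents, and so on the space $\ML$ of measured laminations. Its value on a closed curve is the $D$-length of the geodesic representative. No homotopic piecewise geodesic loop is $D$-shorter. See \cite{Bon,BIPP}.

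\begin{Definition}
The function $\ell$ is \emph{regular} if there are $C,c>0$ such that:

(R1) $D(v,w)\leqslant C\dist(v,w)^c$ whenever $\dist(v,w)\leqslant1$;

(R2) if a path $u,v,w$ consists of two unit segments and turns by the exterior angle $\psi\in(0,\pi]$ at $v$, then $D(u,v)+D(v,w)-D(u,w)\geqslant c\psi^C$.
\end{Definition}

By (R1) and the case $u=w$ of (R2), a regular function is comparable to hyperbolic length.

\subsection{Curve complex}

A finite set $\X\subset V(S)$ is \emph{rigid} if every injection $\X\to V(S)$ that takes disjoint curves to disjoint curves is induced by an element of $\Mod^\pm(S)$.

\begin{Theorem}[Aramayona--Leininger \cite{AL}]\label{AL}
Every finite set of curves is contained in a finite rigid set.
\end{Theorem}

We also use a finite set $\mathfrak B\subset V(S)$ such that the numbers $i(x,\beta)$, $\beta\in\mathfrak B$, determine $x\in\ML$ \cite{FLP}.

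\subsection{Train tracks}

Let $\tau$ be a maximal birecurrent train track with trivalent switches. Its real weight systems form a $d$-dimensional space $W$, with lattice $W_\Z$ and norm $|x|=\sum_b|x_b|$. The cone $P$ of non-negative weights embeds in $\ML$, and we call it a \emph{chart}. We use the following standard facts \cite{PH,Mos}.

Finitely many charts cover $\ML$. Lattice points are integral multicurves. Mapping classes and the functions $i(\cdot,\beta)$, $\beta\in V(S)$, are piecewise linear. If $i(x,y)=0$, then $x+y$ is the union of $x$ and $y$. In particular, the components of a multicurve are linearly independent.

Train paths lift to uniform quasi-geodesics. Two lifted train rays that leave a switch along different branches never meet again and have different endpoints. By compactness, the visual angle between these endpoints, seen from the switch, is bounded below. We call this \emph{uniform divergence}.

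For a cone $U$, let $\vol(U)$ be the Lebesgue measure of $\{x\in U:|x|\leqslant1\}$. Diameters and neighborhoods of cones are measured on $\{|x|=1\}$. Mirzakhani's equidistribution theorem \cite{Mir08} gives $c>0$ such that every open cone $U\subset P$ satisfies
\begin{equation}\label{mirz}
\liminf_{n\to\infty}n^{-d}\,\#\{\gamma\in V(S)\cap U:|\gamma|\leqslant n\}\geqslant c\vol(U).
\end{equation}

A \emph{word} $p$ is a finite train path, up to reversal. Its length is its number of branches, and $[p]$ is the vector that counts its visits to each branch. For $x\in P$, glue foliated rectangles of widths $x_b$ along the switches to obtain the usual neighborhood $N(x)$. Let $x(p)$ be the width of the band of leaves that follow $p$. This is continuous in $x$, and it counts the occurrences of $p$ when $x$ is integral. If $x(p)>0$, we call $p$ a \emph{word of $x$}. In that case, for $p$ of length $n$, the number $x(p)$ is the value at $x$ of an integral linear form of norm at most $Cn$.

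Two words \emph{cross} if they have the form $awb$ and $a'wb'$, where $w$ is nonempty, the branch $a$ arrives on the left of $a'$, and the branch $b$ leaves on the right of $b'$. Two lifted bi-infinite train paths have linked endpoints exactly when they meet in this pattern.

\begin{Definition}
A point $x\in P$ is \emph{$B$-typical} if:

(a) all its weights are positive, and no leaf of $N(x)$ runs from a cusp to a cusp;

(b) $|\varphi(x)|\geqslant B^{-1}\|\varphi\|^{-d}|x|$ for every nonzero integral linear form $\varphi$ on $W$;

(c) every word $p$ of $x$ of length $n$ satisfies $\big|[p]/n-x/|x|\big|\leqslant Bn^{-1/B}$.

\noindent It is \emph{typical} if it is $B$-typical for some $B\geqslant 1$.
\end{Definition}

\begin{Lemma}
Almost every $x\in P$ is typical.
\end{Lemma}

\begin{proof}
For positive weights, (a) says that the lamination is maximal, which holds almost everywhere. Condition (b) follows from the Borel--Cantelli lemma.

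For (c) we use the theorem of Athreya and Forni \cite{AF}. On every translation surface and in almost every direction, there are $K,\kappa>0$ with the following property. The average of a smooth function $F$ over any nonsingular orbit segment of length $T\geqslant1$ differs from its mean by at most $K\|F\|_{H^1}T^{-\kappa}$.

Fix a complex structure on $S$. The vertical foliation identifies its holomorphic quadratic differentials with $\ML$ \cite{HM}. Maximal laminations come from differentials with simple zeros, where this map is locally Lipschitz. Apply the theorem to orientation double covers and use Fubini's theorem. For almost every $x$, the estimate then holds for the corresponding vertical foliation. This foliation has no saddle connections, so it is isotopic to the one obtained from $N(x)$ by collapsing the complementary triangles.

Slide a middle tie of the branch $b$ along the leaves to finitely many horizontal segments, of total width $x_b$. This changes crossing numbers by a bounded amount. Bound these crossing numbers above and below by integrals of bump functions, smoothed horizontally at scale $T^{-\kappa/2}$. A leaf segment of length $T$ therefore crosses the tie $Tx_b/\mathrm{Area}+O(T^{1-\kappa/2})$ times. Dividing by the sum over $b$ gives (c).
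\end{proof}

\subsection{Hitchin representations}

A representation $\rho:\pi\to\mathrm{PSL}_m(\R)$ is \emph{Hitchin} if it can be deformed to a Fuchsian representation, of either orientation, followed by the irreducible representation of $\mathrm{PSL}_2(\R)$ \cite{Hit}. It lifts to $\mathrm{SL}_m(\R)$.

By Labourie \cite{Lab}, $\rho$ is irreducible, and for $\gamma\neq1$ the eigenvalues of $\rho(\gamma)$ are real, distinct and of one sign. There is an equivariant H\"older map $(\xi^1,\dots,\xi^{m-1})$ from $\partial\HH$ to complete flags, taking distinct points to transverse flags. The image of $\xi^1$ is a $C^1$ curve with tangent lines $\xi^2$, and the dual statement holds for $\xi^{m-1}$.

\begin{Theorem}[Bridgeman--Canary--Labourie \cite{BCL}]\label{BCL}
Let $\rho,\rho':\pi\to\mathrm{PSL}_m(\R)$ be Hitchin.

\emph{(1)} If $\alpha,\beta\in\pi$ have disjoint axes, then any $m$ of the $2m$ eigenlines of $\rho(\alpha)$ and $\rho(\beta)$ are independent.

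\emph{(2)} If $g\geqslant3$ and $\lambda_1(\rho(\gamma))=\lambda_1(\rho'(\gamma))$ for every $\gamma\in\pi$ represented by a non-separating curve, then $\rho$ and $\rho'$ are conjugate in $\mathrm{PGL}_m(\R)$.
\end{Theorem}

\subsection{Examples of regular length functions}

\begin{Lemma}
The Hilbert length of a Hitchin representation is regular.
\end{Lemma}

\begin{proof}
Let $v(y)$ span $\xi^1(y)$, and let $u(x)$ be a covector with kernel $\xi^{m-1}(x)$. By \cite{BCLS,MZ}, we have $\ell_\rho=i(\mu,\cdot)$, where $\mu$ is, up to a constant factor, the symmetrization of the measure
\[
[x,x']\times[y,y']\longmapsto\left|\log\frac{\langle u(x),v(y)\rangle\langle u(x'),v(y')\rangle}{\langle u(x),v(y')\rangle\langle u(x'),v(y)\rangle}\right|.
\]
Let $\nu,\nu^*$ be the measures on $\partial\HH$ given by arc length on the images of $\xi^1,\xi^{m-1}$. With respect to $\nu^*\times\nu$, the displayed measure has the continuous density
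\[
\big|\langle u,v\rangle\langle\dot u,\dot v\rangle-\langle\dot u,v\rangle\langle u,\dot v\rangle\big|\big/\langle u,v\rangle^2 .
\]
This is positive because $\xi^2(y)$ is transverse to $\xi^{m-2}(x)$. So $\mu$ is comparable to $\nu^*\times\nu+\nu\times\nu^*$ on compact sets of geodesics.

An arc $J$ of visual length $r$ satisfies $cr^C\leqslant\nu(J)\leqslant Cr^c$, and likewise for $\nu^*$. The upper bound is H\"older continuity. For the lower bound, some $\gamma$ of word length at most $C|\log r|+C$ moves the endpoints of $J$ a definite distance apart. The map $\xi^1$ is injective, and $\rho(\gamma)$ is $Cr^{-C}$-Lipschitz on projective space.

By cocompactness it suffices to check regularity in a compact set. The geodesics that meet $[v,w]$ and have one given endpoint have their other endpoints in an arc of length at most $C\dist(v,w)$. This gives (R1). For (R2), take the geodesic through the midpoints of the two segments, perpendicular to the bisector of the corner. It separates $v$ from $u$ and $w$, and stays at distance at least $c\psi$ from all three. So a box of geodesics with sides $c\psi$ does the same, and each of them contributes $2$ to the left side of (R2).
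\end{proof}

\section{General theory}\label{gen}

In this section $\ell,\ell'$ are regular length functions, and $P\subset W$, $P'\subset W'$ are charts.

\subsection{Cones on which length is almost linear}

We use the familiar unzipping of a train track \cite{PH,ZB}. Suppose that $x$ satisfies (a). Cut $N(x)$ along the leaf issuing from each cusp, through its first $n$ rectangles. This leaves at most $Cn$ narrower rectangles $e$. Collapsing their ties gives a track $\tau_n(x)$ carried by $\tau$, whose complementary regions are again triangles. Its cone of weights $Q_n(x)\subset P$ is called an \emph{$n$-cell}.

The widths $x_e$ are integral linear forms in $x$ of norm at most $Cn$, and $Q_n(x)$ is the set where these forms are non-negative. Every interior point that satisfies (a) produces the same track. Thus the $n$-cells are finite in number, have disjoint interiors, and cover $P$.

Two leaves that pass through one rectangle of $N(x)$ and diverge within $n$ steps are separated by a cut. Hence each $e$ determines a word $p_e$ of length $2n+1$, centered at $e$, which is followed by every train path of $\tau_n(x)$ through $e$.

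After bivalent switches are erased, the tracks $\tau_n(x)$ have boundedly many branches. So they fall into finitely many homeomorphism classes. Choose one cell from each class and call it a \emph{model}. Every $n$-cell is the image of a model under a homeomorphism $h$ that takes track to track. On the model, $h$ is an integral linear map with
\begin{equation}\label{height}
|hy|\leqslant Cn|y|.
\end{equation}
We fix such an $h$ for each cell, and use it to copy objects from the model to the cell.

\begin{Lemma}\label{cells}
Let $Q$ be an $n$-cell.

\emph{(1)} We have $\vol(Q)\geqslant cn^{-d}$, so there are at most $Cn^d$ cells. For $L\geqslant n$, the cell $Q$ contains at most $CL^d\vol(Q)$ lattice points of norm at most $L$.

\emph{(2)} $Q$ contains at most $C$ curves of norm at most $n$.

\emph{(3)} For typical $x$, the diameter of $Q_n(x)$ tends to $0$. Hence, for each $r>0$, the total volume of the $n$-cells of diameter at least $r$ tends to $0$.

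\emph{(4)} There is a linear form $A_Q$ with $|\ell(y)-A_Q(y)|\leqslant Ce^{-cn}|y|$ for all $y\in Q$.
\end{Lemma}

\begin{proof}
\textbf{(1)} By \eqref{height}, $Q$ contains $d$ independent lattice vectors of norm at most $Cn$. This gives the volume bound. Let $\Pi$ be the half-open parallelepiped they span. For the lattice points $z$ in question, the sets $z+\Pi$ lie in $Q\cap\{|y|\leqslant CL\}$, and their multiplicity of overlap is at most the volume of $\Pi$, where $W_\Z$ has covolume one. The count follows.

\textbf{(2)} Suppose that such a curve passed through some $e$ twice. Its periodic train path would read the same from two different positions for more than a period. The curve would then be a proper power or homotopic to its inverse, which is impossible. So all its weights on the unzipped track are $0$ or $1$.

\textbf{(3)} If $y\in Q_n(x)$, every word of $y$ of length $n$ is a word of $x$. The vector $y/|y|$ is the average of the vectors $[p]/n$ with weights $y(p)/|y|$. Now apply (c).

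\textbf{(4)} Given a lifted bi-infinite train path with a marked branch, project the ends of that branch to the corresponding geodesic. Let $F$ be the signed $D$-distance between the projections. Summing $F$ along a closed train path gives its length $\ell$. If two paths agree for $n$ steps on both sides of the marked branch, their geodesics are $Ce^{-cn}$-close near it. By (R1), their values of $F$ differ by at most $Ce^{-cn}$. Take $A_Q(y)=\sum_ey_eF_e$, where $F_e$ is the value on any extension of $p_e$. The estimate holds for lattice points, and extends by homogeneity and continuity.
\end{proof}

\begin{Lemma}\label{push}
For each model $Q$ there is a model $Q_1$ with the following property. For every finite $\X\subset V(S)$, some homeomorphism maps $Q_1$ linearly into $Q$ and maps $\X$ into the interior of $Q$.
\end{Lemma}

\begin{proof}
Take a typical $x$ in the interior of $Q$. Along a subsequence, $Q_n(x)=h_nQ_1$ for one model $Q_1$, and these cells shrink to the ray of $x$. For a curve $\beta$ in the interior of $Q_1$, we have $|h_n\beta|\geqslant n$ and $h_n\beta\to x$ projectively. For any curve $\alpha$, the number $i(h_n\alpha,h_n\beta)$ is constant. So every projective limit of $h_n\alpha$ has zero intersection with $x$. It is supported on $x$ by maximality, and is a multiple of $x$ by (c). Thus $h_n$ works for large $n$.
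\end{proof}

\subsection{Convexity and the derivative of length}

Convexity of hyperbolic length in linear coordinates goes back to \cite{MR,Mir04}. We need a quantitative form, which we prove by the exchange argument of Aubry--Mather theory \cite{Ban}.

\begin{Lemma}\label{convex}
The function $\ell$ is convex on $P$, and so is $i(\cdot,\beta)$ for every curve $\beta$. If $p,q$ are crossing words of length at most $n$, then for $x,y\in P$,
\begin{equation}\label{defect}
\ell(x)+\ell(y)-\ell(x+y)\geqslant e^{-Cn}\min\{x(p),y(q)\}.
\end{equation}
\end{Lemma}

\begin{proof}
Consider finite sums $\Gamma$ of closed train paths, not necessarily simple, with positive rational coefficients. Let $\Gamma(p)$ be the weighted number of occurrences of $p$. For rational $z\in P$, let $\ell_*(z)$ be the infimum of $\ell(\Gamma)$ over the sums with branch weights $z$. We claim that every such sum satisfies
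\begin{equation}\label{swap}
\ell_*(z)\leqslant\ell(\Gamma)-e^{-Cn}\min\{\Gamma(p),\Gamma(q)\}.
\end{equation}

We may assume that the minimum, say $a$, is positive. Multiply $\Gamma$ by a large integer and replace multiples of loops by powers. Then all coefficients are $1$, all loops are long, and $a$ is large. Choose greedily $k\geqslant ca/n$ occurrences of $p$ and $k$ of $q$, separated along $\Gamma$ by gaps exceeding a large constant. Pair them, and reconnect each pair $awb,a'wb'$ as $awb',a'wb$. The result $\Gamma'$ has the same branch weights.

Each pair determines a crossing of the geodesic representatives of $\Gamma$. By uniform divergence, in the universal cover this crossing is a bounded distance from $w$, and the angle between the forward directions is at least $e^{-Cn}$. Because of the gaps, the crossings occur along the geodesics in the same order as the chosen occurrences, and more than $2$ apart. Reconnecting the geodesics there gives loops homotopic to $\Gamma'$, with $2k$ corners and total $D$-length $\ell(\Gamma)$. Cutting the corners and using (R2) proves \eqref{swap}.

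Now take a minimizing sequence $\Gamma_j$ for $z$ that converges to a current. The numbers $\Gamma_j(p)$ converge to the corresponding masses of the limit. By \eqref{swap}, no two crossing words both have positive limiting mass. So the limit is a measured lamination carried by $\tau$ with weights $z$, that is, $z$ itself. Hence $\ell_*=\ell$.

Since $\ell_*$ is subadditive, $\ell$ is convex. Applying \eqref{swap} to the formal sum of $x$ and $y$ gives \eqref{defect} at rational points, and continuity gives it everywhere. The argument used only (R2). It therefore applies to $i(\cdot,\beta)+\varepsilon\ell$, and we let $\varepsilon\to0$.
\end{proof}

Let $x$ be $B$-typical with $|x|=1$. By (b), $Q_n(x)$ contains the ball of radius $cB^{-1}n^{-d-1}$ about $x$. By Lemma~\ref{cells}(4), every subgradient of $\ell$ at $x$ is then exponentially close to $A_{Q_n(x)}$. Thus $\ell$ is differentiable at $x$, and
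\begin{equation}\label{grad}
\|d\ell_x-A_{Q_n(x)}\|\leqslant CBe^{-cn}.
\end{equation}

\begin{Lemma}\label{dioph}
Let $\varepsilon>0$. For almost every $x\in P$ there is $c_x>0$ such that
\[
|d\ell_x(u)|\geqslant c_x\exp(-|u|^\varepsilon)\qquad\text{for all nonzero }u\in W_\Z .
\]
\end{Lemma}

\begin{proof}
Fix $B$ and put $\kappa=1/B$. We work in the set $\mathcal K$ of $B$-typical points with $\frac12\leqslant|x|\leqslant1$, and constants may depend on $B$.

\textbf{First step.} We show that for nonzero $u\in W_\Z$ and large $s$, uniformly in $u$,
\begin{equation}\label{small}
\operatorname{Leb}\{x\in\mathcal K:|d\ell_x(u)|\leqslant e^{-s}\}\leqslant Cs^{-\kappa}.
\end{equation}
Let $x$ and $y=x+tu$ belong to this set, so that $|t|\leqslant2$. By convexity, $\ell$ varies by at most $2e^{-s}$ on $[x,y]$. Hence $\ell(x)+\ell(y)-\ell(x+y)\leqslant4e^{-s}$.

Let $p$ be a shortest word of $y$ that is not a word of $x$, if there is one, and let $n$ be its length. All words of length at most two are words of $x$, so $p=awb$ with $w$ nonempty. In the band of leaves of $x$ that follow $w$, those arriving through $a$ and those leaving through $b$ form nonempty sub-bands on opposite sides. By (a) there is a gap between them. The leaves in the gap follow a word $q$ that crosses $p$. By (b), both $y(p)$ and $x(q)$ are at least $cn^{-d}$. So \eqref{defect} forces $n\geqslant cs$.

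Thus $x$ and $y$ share a word of length comparable to $s$. By (c), their directions differ by at most $Cs^{-\kappa}$. Their lengths differ by at most $2e^{-s}$, and $\ell$ is Lipschitz on compact subsets of the interior of $P$. So $|x-y|\leqslant Cs^{-\kappa}$. Integrating over the lines parallel to $u$ gives \eqref{small}.

\textbf{Second step.} Let $H$ be a large power of $2$, let $R=(d+1)/\kappa$, and put $s_j=H^{\varepsilon R^{j-d}}$ for $0\leqslant j\leqslant d$. Define
\[
V_j(x)=\spn\{u\in W_\Z:|u|\leqslant H,\ |d\ell_x(u)|\leqslant e^{-s_j}\}.
\]
If $V_d(x)\neq0$, then $V_j(x)=V_{j+1}(x)\neq0$ for some $j<d$. We bound the measure of this event for a fixed $j$.

Choose $n\leqslant Cs_j$ such that the right side of \eqref{grad} is at most $e^{-s_j}/(4H)$. For each $n$-cell $Q$ choose, if possible, a nonzero $u_Q\in W_\Z$ with $|u_Q|\leqslant H$ and $|A_Q(u_Q)|\leqslant e^{-s_j}/2$. If $x$ lies in the event and $Q=Q_n(x)$, then $u_Q$ exists, since a generator of $V_{j+1}(x)$ qualifies. Moreover $u_Q\in V_j(x)=V_{j+1}(x)$. By Cramer's rule,
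\[
|d\ell_x(u_Q)|\leqslant CH^de^{-s_{j+1}}\leqslant e^{-s_{j+1}/2}.
\]
By \eqref{small} and Lemma~\ref{cells}(1), the event has measure at most $Cs_j^ds_{j+1}^{-\kappa}=C/s_j$.

These bounds are summable over $H$. So almost every $x$ has $V_d(x)=0$ for all large $H$. This gives the assertion with $(2|u|)^\varepsilon$ in place of $|u|^\varepsilon$, which suffices since $\varepsilon$ is arbitrary.
\end{proof}

\subsection{Equal lengths come from linear maps}

We now cover the solutions of $\ell(z)=\ell'(z')$ by few subspaces, in the spirit of the determinant method \cite{BP}.

\begin{Proposition}\label{linear}
For every $\varepsilon>0$ there is a finite set $\mathcal M$ of invertible rational linear maps $W\to W'$ with the following property. For each large $L$, one can discard at most $\varepsilon L^d$ lattice points from each of $P$ and $P'$ so that any remaining lattice points $z\in P$, $z'\in P'$ of norm at most $L$ with $\ell(z)=\ell'(z')$ satisfy $z'=Mz$ for some $M\in\mathcal M$.
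\end{Proposition}

\begin{proof}
We may assume that $L$ is a power of $2$, and it suffices to discard $C\varepsilon L^d$ points with $C$ independent of $\varepsilon$. Put $\delta=1/(4d)$ and $n(H)=\lceil H^\delta\rceil$. Choose cones $\mathcal K\subset P$ and $\mathcal K'\subset P'$ of typical points, with complements of volume at most $\varepsilon$. We require that \eqref{grad} and Lemma~\ref{dioph}, with exponent $\delta/(4d+4)$, hold on them with uniform constants.

For $x\in\mathcal K$ and $x'\in\mathcal K'$, let $V_H(x,x')$ be the span of the lattice vectors $(u,u')\in W\times W'$ with
\[
\max\{|u|,|u'|\}\leqslant H,\qquad|A_{Q_{n(H)}(x)}(u)-A'_{Q_{n(H)}(x')}(u')|\leqslant\exp(-H^{\delta/2}).
\]
This space depends only on the two cells. So for each $H$ there are at most $CH^{1/2}$ such spaces.

\textbf{First step: transversality.} For large $H$, the space $V_H(x,x')$ meets $W\times0$ and $0\times W'$ trivially. Suppose that it meets $W\times 0$. Then some integral combination of generators, with coefficients at most $CH^d$, equals $(u,0)$ with $0<|u|\leqslant CH^{d+1}$. By \eqref{grad},
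\[
|d\ell_x(u)|\leqslant CH^{d}\exp(-H^{\delta/2}).
\]
But Lemma~\ref{dioph} gives $|d\ell_x(u)|\geqslant c\exp(-CH^{\delta/4})$, a contradiction. The other factor is symmetric. Hence $\dim V_H\leqslant d$, and in case of equality $V_H$ is the graph of an invertible rational map.

\textbf{Second step: lowering the scale.} Suppose that $V=V_L(x,x')$ has dimension $d$ and is spanned by lattice vectors of norm at most $H$, where $H$ is large and $H\leqslant L/2$. We claim that $V=V_H(x,x')$. Each of these vectors $(u,u')$ is a combination of $d$ generators of $V_L$ with coefficients at most $CL^d$. Hence
\[
|d\ell_x(u)-d\ell'_{x'}(u')|\leqslant CL^d\exp(-L^{\delta/2})\leqslant\tfrac12\exp(-H^{\delta/2}).
\]
By \eqref{grad}, we get $(u,u')\in V_H(x,x')$. The claim follows by comparing dimensions.

\textbf{Third step: counting.} Discard the lattice points of norm at most $L$ in the $n(L)$-cells that miss $\mathcal K$, and likewise for $\mathcal K'$. By Lemma~\ref{cells}(1), there are at most $C\varepsilon L^d$ of them. By Lemma~\ref{cells}(4), every remaining solution $(z,z')$ lies in some $V=V_L(x,x')$.

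The spaces of dimension less than $d$ contain in total $O(L^{d-1/2})$ lattice points of norm at most $L$. If $\dim V=d$, let $H\leqslant L$ be the least power of $2$ such that $V$ is spanned by lattice vectors of norm at most $H$. The last successive minimum of the lattice in $V$ exceeds $H/2$, so $V$ contains at most $CL^d/H$ lattice points of norm at most $L$. By the second step, each large $H$ occurs for at most $CH^{1/2}$ spaces. So the spaces with $H>H_1$ account for at most $CH_1^{-1/2}L^d$ solutions.

Fix $H_1$ so that this is less than $\varepsilon L^d$, and discard the first coordinates of all the solutions just counted. There are only finitely many spaces with $H\leqslant H_1$, independently of $L$. They are the graphs of the required maps.
\end{proof}

Taking $\ell'=\ell$ in each chart of a finite cover, and using \eqref{mirz}, we obtain:

\begin{Corollary}\label{mult}
For each $\varepsilon>0$ there is $k$ such that, for large $L$, after discarding at most $\varepsilon L^d$ curves, $\ell$ takes each value in $[0,L]$ on at most $k$ curves. In particular, the number of distinct values of $\ell|_{V(S)}$ in $[0,L]$ lies between $cL^d$ and $CL^d$.
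\end{Corollary}

\subsection{From linear maps to mapping classes}

In this subsection $M:W\to W'$ is an invertible rational linear map, and $O$ is an open cone in $P\cap M^{-1}P'$. We assume that $\ell=\ell'\circ M$ on a closed cone $E\subset O\cup\{0\}$ with $\vol(E)>0$. Fix an integer $k>0$ such that $kM$ and $kM^{-1}$ are integral.

The set $E$ need not contain any prescribed configuration of curves. The next lemma shows that it does so approximately.

\begin{Lemma}\label{good}
In each model choose finitely many interior lattice points, and finitely many subcones with nonempty interior. Let $K>0$. For all large $n$ there is an $n$-cell in $O\cup\{0\}$ in which the copy of each chosen subcone meets $E$ in positive volume, and the copy $z$ of each chosen point satisfies
\begin{equation}\label{approx}
|\ell(z)-\ell'(Mz)|\leqslant e^{-Kn}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $U_r$ be the open $r$-neighborhood of $E$. Let $E_1$ be the set of $x\in E$ such that $x$ and $Mx$ are $B$-typical and $d\ell_x=d\ell'_{Mx}\circ M$. Two locally Lipschitz functions have the same derivative almost everywhere on the set where they agree. So, given $\varepsilon>0$, we can choose $r$ and $B$ with $U_{3r}\subset O$ and $\vol(U_{3r}\setminus E_1)\leqslant\varepsilon$. The constants $C,c$ below do not depend on $\varepsilon,r,B$.

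By \eqref{mirz} and Lemma~\ref{cells}(2), at least $cn^d$ cells meet $U_r$. By parts (1) and (3) of that lemma, all but $o(n^d)$ of them lie in $U_{2r}$. The copy of a chosen subcone has volume at least $cn^{-d}$, by \eqref{height}. So at most $C\varepsilon n^d$ of these cells fail the condition on subcones.

The copies of the chosen points have norm at most $Cn$. Let $n'$ be a large constant multiple of $n$, and let $z\in U_{2r}$ be a lattice point of norm at most $Cn$. Suppose that $z\in Q_{n'}(x)$ for some $x\in E_1$. For large $n$, Lemma~\ref{cells}(4), \eqref{grad} and the convexity of $\ell'$ give
\[
\ell(z)-e^{-Kn}\leqslant d\ell_x(z)=d\ell'_{Mx}(Mz)\leqslant\ell'(Mz).
\]
Every other $n'$-cell that meets $U_{2r}$ either lies in $U_{3r}\setminus E_1$ or has diameter at least $r$. These cells have total volume at most $\varepsilon+o(1)$. By Lemma~\ref{cells}(1), they contain at most $C(\varepsilon+o(1))n^d$ of the points $z$.

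The same argument for the lattice points $kMz$, the set $ME_1$ and the cells of $P'$ gives the reverse inequality, with a similar number of exceptions. The chosen points are interior, so each exception spoils at most one $n$-cell. For small $\varepsilon$ some cell remains.
\end{proof}

\begin{Proposition}\label{local}
There are $f\in\Mod^\pm(S)$, a rational $t>0$ and a cone $\Delta\subset O\cup\{0\}$ with $\vol(\Delta\cap E)>0$ such that $Mx=t\,f(x)$ for all $x\in\Delta$.
\end{Proposition}

\begin{proof}
\textbf{First step: the configuration.} Fix a model $Q$, and let $Q_1$ be as in Lemma~\ref{push}. A \emph{marked simplex} consists of curves $\alpha_0,\dots,\alpha_d\in Q_1$ with two properties. The curves $\alpha_1,\dots,\alpha_d$ span a cone $\Delta$ with $\alpha_0$ in its interior, and $i(\cdot,\beta)$ is linear on $\Delta$ for every $\beta\in\mathfrak B$.

These functions are all linear on some open subcone of $Q_1$, and curves are projectively dense in it. If the curves are colored with $k^2$ colors, one color is dense in a smaller open cone, so some marked simplex is monochromatic. By compactness, there is a finite set $\X_1$ of curves such that every coloring of $\X_1$ with $k^2$ colors has a monochromatic marked simplex.

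Let $\X_2\supset\X_1$ be a finite rigid set (Theorem~\ref{AL}). For each $\alpha\in\X_2$ add a pants decomposition $\Pi\ni\alpha$. For each $\beta\in\Pi$ add two further curves $\beta',\beta''$, each of which completes $\Pi\setminus\beta$ to a pants decomposition. Call the resulting set $\X_3$.

Move all these objects, including $\mathfrak B$, by a homeomorphism from Lemma~\ref{push}, so that $\X_3$ lies in the interior of $Q$. Do this for every model. Apply Lemma~\ref{good} to the curves of $\X_3$, the sums of disjoint pairs of them, and the cones of the marked simplices in $\X_1$. We keep the same names for the copies in the resulting $n$-cell. The constant $K$ is fixed in the next step.

\textbf{Second step: disjointness.} If $\alpha,\beta\in\X_3$ are disjoint, then $\ell(\alpha+\beta)=\ell(\alpha)+\ell(\beta)$. By \eqref{approx},
\[
\ell'(M\alpha)+\ell'(M\beta)-\ell'(M\alpha+M\beta)\leqslant3e^{-Kn}.
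\]
The integral multicurves $kM\alpha$ and $kM\beta$ have norm at most $Cn$. Two periodic train paths with periods at most $Cn$ that agree for $2Cn$ steps agree forever. So if these multicurves intersect, they contain crossing words of length at most $2Cn+2$. By \eqref{defect}, the left side above is then at least $e^{-C'n}$, with $C'$ independent of $K$. Taking $K>C'$ and $n$ large, we conclude that $i(M\alpha,M\beta)=0$.

\textbf{Third step: curves go to multiples of curves.} Let $\alpha\in\X_2$, with its pants decomposition $\Pi$. The $3g-3$ multicurves in $M\Pi$ are independent and have zero intersection numbers. Hence their components form a pants decomposition $\Pi'$, and $M\spn\Pi=\spn\Pi'$.

Let $\beta\in\Pi$, and suppose that every curve of $\Pi'$ occurs in $M(\Pi\setminus\beta)$. Then $M\beta'$ and $M\beta''$ do not cross $\Pi'$, so $\beta',\beta''\in\spn\Pi$. The images of $\beta,\beta',\beta''$ in the line $\spn\Pi/\spn(\Pi\setminus\beta)$ are nonzero, so two of them are positive multiples of each other. Moving the negative terms of this relation to the other side equates two different weighted multicurves, which is impossible.

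Therefore $M\spn(\Pi\setminus\beta)$ is a coordinate hyperplane of $\spn\Pi'$. Intersecting over all $\beta\neq\alpha$ shows that $M\alpha=t_\alpha\alpha'$ for a curve $\alpha'$ and some $t_\alpha>0$. The map $\alpha\mapsto\alpha'$ is injective and preserves disjointness on $\X_2$. So it is induced by some $f\in\Mod^\pm(S)$.

\textbf{Fourth step: a cone.} Both $kt_\alpha$ and $k/t_\alpha$ are integers, so $t_\alpha$ takes at most $k^2$ values. Hence $t_\alpha$ has a constant value $t$ on some marked simplex, with cone $\Delta$. For $\beta\in\mathfrak B$, the function
\[
x\longmapsto i(Mx,f\beta)-t\,i(x,\beta)
\]
is convex and homogeneous on $\Delta$. It vanishes at $\alpha_1,\dots,\alpha_d$, so it is non-positive. It also vanishes at the interior point $\alpha_0$, so it is identically zero. By the choice of $\mathfrak B$, we get $Mx=t\,f(x)$ on $\Delta$.
\end{proof}

\section{Applications to Hitchin representations}\label{app}

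Recall that a \emph{Nash} manifold or function is one that is both analytic and semialgebraic. We use three facts from \cite[Chapters 2 and 8]{BCR}.

(N1) The ring of Nash functions on a Nash submanifold of $\R^N$ is Noetherian.

(N2) The zero set of a nonzero Nash function on a connected Nash manifold has smaller dimension than the manifold, and so does its Zariski closure.

(N3) Let $F,G$ be continuous semialgebraic functions on a closed semialgebraic set, with $F^{-1}(0)\subset G^{-1}(0)$. Then $|G(\eta)|^N\leqslant C(1+\|\eta\|)^{C}|F(\eta)|$ for some $N,C$.

\subsection{From positive measure to all curves}

\begin{Proposition}\label{spread}
Let $\rho,\rho'$ be Hitchin representations of $\pi$, and let $t>0$ be rational. If $\ell_\rho=t\ell_{\rho'}$ on a subset of $\ML$ of positive measure, then $\ell_\rho=t\ell_{\rho'}$ on $V(S)$.
\end{Proposition}

\begin{proof}
Let $\mathcal R\subset\operatorname{Hom}(\pi,\mathrm{SL}_m(\R)\times\mathrm{SL}_{m'}(\R))$ be the set of pairs of lifts of Hitchin representations. It is a union of components and consists of smooth points \cite{Gol84}. So it is a closed Nash manifold, and it is invariant under $\operatorname{Aut}(\pi)$. Let $\eta\in\mathcal R$ lift $(\rho,\rho')$, and write $t=a/b$ with integers $a,b$. Since eigenvalues are simple, the functions
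\[
F_\gamma(\sigma,\sigma')=e^{b\ell_\sigma(\gamma)}-e^{a\ell_{\sigma'}(\gamma)},\qquad\gamma\in V(S),
\]
are Nash on $\mathcal R$. Their common zero set $\mathcal Z$ is closed and $\operatorname{Aut}(\pi)$-invariant. We shall approximate $\eta$ by points of $\mathcal Z$.

By (N1), finitely many curves suffice to define $\mathcal Z$, and so do their images under any homeomorphism. By Lemma~\ref{push}, each model has such a finite set $\mathfrak F$ in its interior. For each model choose also a connected finite union $\Omega_0$ of closed complementary triangles of its lifted track, whose translates cover $\HH$. Then $\Sigma_0=\{s\in\pi:s\Omega_0\cap\Omega_0\neq\emptyset\}$ is a finite generating set. Embed $\mathcal R$ in Euclidean space by evaluating on $\Sigma_0$. By (N3),
\begin{equation}\label{loj}
\min\{1,\dist(\zeta,\mathcal Z)\}^N\leqslant C(1+\|\zeta\|)^C\sum_{\gamma\in\mathfrak F}|F_\gamma(\zeta)|\qquad(\zeta\in\mathcal R).
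\end{equation}

Apply Lemma~\ref{good} to $\ell_\rho$ and $t\ell_{\rho'}$, with $M$ the identity, the sets $\mathfrak F$, and a large $K$. For large $n$ we obtain an $n$-cell, with its homeomorphism $h$. Draw the track of this cell in a fixed neighborhood of $\tau$, transverse to the ties. The boundary of each complementary triangle passes through at most $Cn$ rectangles, so the lifted triangles have diameter at most $Cn$. Choose a lift $\tilde h$ such that $\Omega=\tilde h\Omega_0$ contains a base point $o$, and let $h_*$ be the associated automorphism of $\pi$. Then $\operatorname{diam}\Omega\leqslant Cn$, and the elements of $\Sigma=h_*\Sigma_0$ have word length at most $Cn$.

It follows that $\|\eta\circ h_*\|\leqslant e^{Cn}$. By \eqref{approx}, also $|F_\gamma(\eta\circ h_*)|\leqslant e^{(C-K)n}$ for $\gamma\in\mathfrak F$. So \eqref{loj} provides $\eta_n\in\mathcal Z$ with
\[
\|\eta_n(s)-\eta(s)\|\leqslant e^{-K'n}\qquad(s\in\Sigma),
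\]
where $K'$ can be made as large as we like by the choice of $K$.

Fix $\gamma\in\pi$. The translates of $\Omega$ that meet the segment $[o,\gamma o]$ cover it. For large $n$ they correspond to elements of word length at most $Cn$, with $C$ independent of $\gamma$. So there is a chain of such elements $1=\gamma_0,\gamma_1,\dots,\gamma_l=\gamma$ with $s_j=\gamma_{j-1}^{-1}\gamma_j\in\Sigma$ and $l\leqslant e^{Cn}$. We have
\[
\eta_n(\gamma)\eta(\gamma)^{-1}=\prod_{j=1}^l\eta(\gamma_{j-1})\,\eta_n(s_j)\eta(s_j)^{-1}\,\eta(\gamma_{j-1})^{-1}.
\]
Each factor is within $e^{(C-K')n}$ of the identity. If $K'$ is large, the product tends to the identity. Thus $\eta_n\to\eta$, and $\eta\in\mathcal Z$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

Let $\widehat{\mathcal G}$ be the set of pairs $(t,f)$, with $t>0$ and $f\in\Mod^\pm(S)$, such that $\ell_\rho=t\,\ell_{\rho'}\circ f$ on $V(S)$. This set is finite. Indeed, $t$ is the ratio of the shortest simple lengths, and $f$ sends a fixed filling set of curves to one of finitely many sets.

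Suppose that the theorem fails. Then there is $a>0$ such that, for arbitrarily large $L$, at least $aL^d$ curves $\gamma$ of length at most $L$ have a partner $\delta\notin\mathcal G\gamma$ with $\ell_{\rho'}(\delta)=\ell_\rho(\gamma)$. By Corollary~\ref{mult}, we can keep half of these curves so that each $\delta$ is the partner of at most $k$ of them, with $k$ independent of $L$.

Apply Proposition~\ref{linear} to all pairs of charts in a finite cover, with $\varepsilon$ much smaller than $a/k$. A definite proportion of the pairs $(\gamma,\delta)$ survives the discarding. So there are charts $P,P'$ and one map $M$ such that, for arbitrarily large $L$, at least $cL^d$ of our pairs satisfy $\delta=M\gamma$.

Let $O$ be the set of interior points $x$ of $P\cap M^{-1}P'$ such that $Mx\neq t\,f(x)$ for all $(t,f)\in\widehat{\mathcal G}$. An equality $\delta=t\,f(\gamma)$ between curves forces $t=1$ and $f\in\mathcal G$. Hence all but $O(L^{d-1})$ of our curves $\gamma$ lie in $O$. By piecewise linearity, $O$ is an open cone whose boundary lies in finitely many hyperplanes. So a closed cone in $O\cup\{0\}$ still contains $cL^d$ of these curves.

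Let $E$ be the part of this closed cone where $\ell_\rho=\ell_{\rho'}\circ M$. A closed cone of volume zero contains only $o(L^d)$ lattice points of norm at most $L$, so $\vol(E)>0$. Proposition~\ref{local} gives $t,f,\Delta$ with $M=tf$ on $\Delta$. Then $\ell_\rho=t\,\ell_{\rho'\circ f_*}$ on $\Delta\cap E$. By Proposition~\ref{spread}, we have $(t,f)\in\widehat{\mathcal G}$. This contradicts $\Delta\subset O\cup\{0\}$. \qed

\subsection{Twisting in all directions}

It remains to pass from marked Hilbert lengths to the representation. Let $\mathcal N\subset\pi$ be the set of elements represented by non-separating curves. Put
\[
\fa=\Big\{Y=(y,y')\in\R^m\times\R^{m'}:\sum y_j=\sum y_j'=0\Big\}.
\]
Let $Y^+$ be obtained by sorting each of $y,y'$ in decreasing order. Call $Y$ \emph{simple} if neither $y$ nor $y'$ has a repeated entry. A pair $\eta$ of Hitchin representations assigns to each $\gamma\neq1$ the simple sorted vector $\lambda_\eta(\gamma)\in\fa$ of logarithms of moduli of eigenvalues.

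Fix $\eta=(\rho,\rho')$, and let $\fa_0$ be the smallest rational subspace of $\fa$ that contains $\lambda_\eta(\mathcal N)$.

\begin{Lemma}\label{sort}
If $Y\in\fa_0$, then $Y^+\in\fa_0$.
\end{Lemma}

\begin{proof}
Let $\mathcal Y$ be the set of Hitchin pairs $\zeta$ with $\lambda_\zeta(\mathcal N)\subset\fa_0$. For $\alpha\in\mathcal N$, write $\pi$ as an HNN extension over $\langle\alpha\rangle$, with stable letter $\beta\in\mathcal N$, so that the Dehn twist $T_\alpha$ sends $\beta$ to $\alpha\beta$. Regard $e^Y$ as a pair of diagonal matrices in the ordered eigenbases of $\zeta(\alpha)$. The twist deformation $\zeta_Y$ \cite{Gol86} agrees with $\zeta$ on $\pi_1(S\setminus\alpha)$ and sends $\beta$ to $e^Y\zeta(\beta)$. It is a Hitchin pair by continuity, and
\[
\zeta_{j\lambda_\zeta(\alpha)}=\zeta\circ T_\alpha^j\qquad(j\in\Z).
\]

\textbf{First step.} Let $\zeta\in\mathcal Y$, and let $\mathfrak b$ be the smallest rational subspace containing $\lambda_\zeta(\alpha)$. We claim that $\zeta_Y\in\mathcal Y$ for all $Y\in\mathfrak b$. The group $e^{\mathfrak b}$ is a connected Nash manifold. The powers of $e^{\lambda_\zeta(\alpha)}$ are Zariski dense in it, because a monomial equal to $1$ on them is equal to $1$ on $e^{\mathfrak b}$. Let $\gamma\in\mathcal N$, and let $\varphi$ be an integral linear form that vanishes on $\fa_0$. The Nash function
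\[
e^Y\longmapsto\exp\varphi(\lambda_{\zeta_Y}(\gamma))-1
\]
vanishes at these powers, since $T_\alpha^j\gamma\in\mathcal N$. By (N2) it vanishes identically, which proves the claim.

\textbf{Second step.} Fix $\alpha\in\mathcal N$. We find $\zeta\in\mathcal Y$ with $\mathfrak b=\fa_0$. Choose finitely many $\gamma_j\in\mathcal N$ such that no proper rational subspace of $\fa_0$ contains all the vectors $\lambda_\eta(\gamma_j)$. Up to conjugacy, each $\gamma_j$ is the image of $\alpha$ under a product of powers of twists along non-separating curves. Concatenate these products into one list of curves $\alpha_1,\dots,\alpha_r$.

For $s\in\R^r$, deform $\eta$ successively along each $\alpha_i$, by $s_i$ times the current value of $\lambda(\alpha_i)$. The result $\eta_s$ lies in $\mathcal Y$ by the first step. The map $s\mapsto\lambda_{\eta_s}(\alpha)$ is analytic and takes all the values $\lambda_\eta(\gamma_j)$. So the preimage of each proper rational subspace of $\fa_0$ has measure zero. There are countably many such subspaces, and we take $\zeta=\eta_s$ with $s$ outside all the preimages.

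\textbf{Third step.} Let $Y\in\fa_0$ be simple. By the first two steps, $\lambda_{\zeta_{sY}}(\beta)\in\fa_0$ for all real $s$. Let $G$ be the first component of $\zeta(\beta)$, written in the eigenbasis for $\alpha$. The axes of $\alpha$ and $\beta\alpha\beta^{-1}$ are disjoint, so by Theorem~\ref{BCL}(1) every principal minor $G_{II}$ is nonzero. As $s\to+\infty$, the sum
\[
\operatorname{tr}\Lambda^j(e^{sy}G)=\sum_{|I|=j}G_{II}\exp\Big(s\sum_{i\in I}y_i\Big)
\]
therefore has a single dominant term, which is comparable to the norm of $\Lambda^j(e^{sy}G)$. So the spectral radius is comparable to this term too. The same holds for the second component, and hence
\[
\lim_{s\to+\infty}\frac{\lambda_{\zeta_{sY}}(\beta)}{s}=Y^+ .
\]
Thus $Y^+\in\fa_0$. Simple vectors are dense in $\fa_0$, and the lemma follows.
\end{proof}

Put $\omega_j=y_1+\dots+y_j$ for $j<m$, and $\omega_j'=y_1'+\dots+y_j'$ for $j<m'$.

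\begin{Lemma}\label{coord}
There are linear coordinates on $\fa_0$ such that each $\omega_j$ and each $\omega_j'$ is a positive multiple of a single coordinate.
\end{Lemma}

\begin{proof}
Treat the primed and unprimed indices as one index set. The sorted vectors of $\fa_0$ form a polyhedral cone that contains no line and has a simple vector $Y_0$ in its interior. So this cone has at least $\dim\fa_0$ facets. For each facet, let $J$ be the set of indices $j$ such that $y_j=y_{j+1}$ on it. Different facets give disjoint sets $J$.

Let $w_J$ reverse each block of entries that are equal on the facet. A vector just across an interior point of the facet is sorted by $w_J$. By Lemma~\ref{sort}, $w_J$ maps an open subset of $\fa_0$ into $\fa_0$, so it preserves $\fa_0$. The vector $Y_J=Y_0-w_JY_0\in\fa_0$ satisfies $\omega_j(Y_J)>0$ for $j\in J$, and $\omega_j(Y_J)=0$ otherwise.

Hence the vectors $Y_J$ are independent, and by their number they form a basis of $\fa_0$. Each $\omega_j$ is a non-negative multiple of one coordinate in this basis. The multiple is nonzero since $\omega_j(Y_0)>0$.
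\end{proof}

\begin{Proposition}\label{marked}
Suppose that $\ell_\rho=\ell_{\rho'}$ on $V(S)$. Then $m=m'$ and, after replacing $\rho'$ by its dual if necessary, $\lambda_1\circ\rho=\lambda_1\circ\rho'$ on $\mathcal N$. If $g\geqslant3$, then $\rho'$ is conjugate to $\rho$ or $\rho^*$.
\end{Proposition}

\begin{proof}
The relation $\omega_1+\omega_{m-1}=\omega_1'+\omega_{m'-1}'$ is integral and holds on $\lambda_\eta(\mathcal N)$. So it holds on $\fa_0$, and we apply Lemma~\ref{coord}.

\textbf{First case:} $\omega_1$ and $\omega_{m-1}$ are not proportional on $\fa_0$. Comparing coordinates gives $\omega_1=\omega_1'$ or $\omega_1=\omega_{m'-1}'$. Duality exchanges these two possibilities.

\textbf{Second case:} they are proportional. Then all four forms are proportional. Inverting $\gamma\in\mathcal N$ exchanges the values of $\omega_1$ and $\omega_{m-1}$, so these two forms are equal. The same is true of the primed forms, and hence all four agree.

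In both cases we may assume that $\lambda_1\circ\rho=\lambda_1\circ\rho'$ on $\mathcal N$. To compare dimensions we use a limit from \cite{BCL}. Take distinct disjoint curves $\alpha,\beta$ and a curve that crosses each of them once. Twisting it gives elements $\alpha^pu\beta^qv\in\mathcal N$ for all $p,q\in\Z$, with fixed $u,v\in\pi$. Let $\Theta$ be the projection to the top eigenline of $\rho(\beta)$ along the other eigenlines. Then
\[
\lim_{q\to+\infty}e^{\lambda_1(\rho(\alpha^pu\beta^qv))-q\lambda_1(\rho(\beta))}
=\big|\operatorname{tr}\big(\rho(\alpha^pu)\,\Theta\,\rho(v)\big)\big|
=\Big|\sum_{j=1}^mc_je^{p\lambda_j(\rho(\alpha))}\Big|.
\]
Every $c_j$ is nonzero, by Theorem~\ref{BCL}(1). The same function of $p$ is given by a sum of $m'$ distinct exponentials with nonzero coefficients, so $m=m'$. The last assertion is Theorem~\ref{BCL}(2).
\end{proof}

\subsection{Proof of Corollary \ref{cor2} and Theorem \ref{main1}}

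Suppose that the set in Corollary~\ref{cor2} does not have density zero. By Theorem~\ref{main2}, the set $\mathcal G$ contains some $f$. Proposition~\ref{marked}, applied to $\rho$ and $\rho'\circ f_*$, proves the corollary.

Now suppose that $\mathcal L_\rho=\mathcal L_{\rho'}$ as in Theorem~\ref{main1}. By Corollary~\ref{mult}, the growth of this set determines the genus, so we may identify $S'$ with $S$. The set in Corollary~\ref{cor2} is then all of $V(S)$, which does not have density zero by \eqref{mirz}. The theorem follows. \qed

\section{Conclusion}

The argument has two independent parts. Section~\ref{gen} uses only conditions (R1) and (R2), and turns many coincidences of lengths into an identity on a set of laminations of positive measure. Section~\ref{app} uses real algebraic geometry to extend this identity to all curves, and twists to recover the representation. It would be natural to test both parts on maximal representations and the other higher Teichm\"uller spaces.

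Two questions about Hitchin representations are not settled here. The first concerns genus two. There Theorem~\ref{main2} and Proposition~\ref{marked} recover the dimension, the marked simple Hilbert lengths up to a homeomorphism, and $\lambda_1$ on non-separating curves up to duality. But Theorem~\ref{BCL}(2) is not available to finish the proof.

The second is whether the unmarked values of $\lambda_1$ on oriented simple curves also determine the representation. Among self-dual representations in genus at least three this follows from Theorem~\ref{main1}, since then $\ell_\rho=2\lambda_1$. In general $\lambda_1$ depends on the orientation of the curve, so it is not a function of the train track weights, and Proposition~\ref{linear} does not apply to it.

\end{document}
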